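\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\lev{\operatorname{lev}}
\allowdisplaybreaks

\begin{document}

\title[The Anderson--Bernoulli model at small disorder]
{On the density of states and eigenvalue spacings for the 1-D Anderson--Bernoulli model at small disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a 1D lattice Schr\"odinger operator with bounded nonconstant IID potential, Bernoulli included, has a continuous and positive density of states in the bulk at every sufficiently small coupling. No arithmetic condition is placed on the coupling or on the energy. This yields the Minami-type inequality conjectured by Bourgain for the Anderson--Bernoulli model. The main step is to prove that all the Furstenberg measures involved have $L^p$ densities.
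\end{abstract}
\maketitle

\section{\bf Introduction}

This paper takes up a conjecture made by Bourgain in \cite[\S5]{B4} about the eigenvalue spacings of the Anderson--Bernoulli (A-B) model. The Hamiltonian is
\be\label{1.1}
H=\lambda V+\Delta\quad\text{on }\ell^2(\mathbb Z),\qquad (\Delta\psi)_n=\psi_{n+1}+\psi_{n-1},
\ee
where the $v_n$ are bounded, nonconstant IID variables. In the A-B model they take two values. We write $H_\Omega$ for the Dirichlet restriction to an interval $\Omega\subset\mathbb Z$, and $\mathcal N$ for the integrated density of states (IDS).

For a site distribution that is H\"older of exponent $\beta$, Proposition 4 in \cite{B4} states that
\be\label{1.2}
\P[H_\Omega\text{ has at least two eigenvalues in }I]\le C|\Omega|^2|I|^2+C|\Omega|\log^2\Big(|\Omega|+\frac1{|I|}\Big)|I|^{1+\beta}.
\ee
The conjecture is that such a bound holds for the A-B model when $\lambda$ is small. The first term in \eqref{1.2} reflects a bounded density of states $k=\mathcal N'$, and this is the real issue.

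The IDS of the A-B model is H\"older continuous \cite{C-K-M,S-V-W}, but singular for large $\lambda$ \cite{C-K-M,M-M}. As $\lambda\to0$ its H\"older exponent in the bulk tends to $1$ \cite{B1}, and is at least $1-C|\lambda|$ away from the band center \cite{H-V}. Bourgain proved in \cite{B2} that $k$ is smooth for a special class of small algebraic couplings, and treated the spacings for these couplings in \cite{B3}. The general results on the dimension \cite{H-S} and the absolute continuity \cite{Ki} of Furstenberg measures also require Diophantine hypotheses. Recently Han \cite{Ha} obtained Poisson statistics at every coupling after unfolding by $\mathcal N$, by a method that does not address the existence of $k$. We know of no published bound on $k$ that is valid for a whole interval of couplings.

Fix $\delta>0$. All energies below lie in $[-2+\delta,2-\delta]$. The constants $c,C,\lambda_0$ depend only on the site distribution, on $\delta$ and on the exponents $p,K,\ve$ in the statements, while $C_\lambda$ may also depend on $\lambda$. Let $\nu_E$ be the Furstenberg (stationary) measure on $\T=\R/\pi\mathbb Z$ of the transfer matrices
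\be\label{1.3}
A(v)=\begin{pmatrix}E-\lambda v&-1\\1&0\end{pmatrix}.
\ee
We prove the following.

\begin{proposition}\label{P1}
Let $2\le p<\infty$ and $K\ge1$. For every $0<|\lambda|<\lambda_0$ and every $|E|\le 2-\delta$, the measure $\nu_E$ has a density $\rho_E$, and
\[
\|\rho_E\|_p\le C,\qquad \|\rho_E(\cdot+r)-\rho_E\|_p\le C_\lambda\Big(\log\frac1r\Big)^{-K}\quad\Big(0<r<\frac12\Big).
\]
\end{proposition}

From this we obtain the density of states and the spacing estimate.

\begin{proposition}\label{P2}
Let $K\ge1$. For every $0<|\lambda|<\lambda_0$, the IDS is continuously differentiable on $[-2+\delta,2-\delta]$. There $c\le k\le C$, and
\be\label{1.4}
|k(E)-k(E')|\le C_\lambda\Big(\log\frac1{|E-E'|}\Big)^{-K}\quad\text{for }|E-E'|<\frac12.
\ee
\end{proposition}

\begin{proposition}\label{P3}
Let $\ve>0$. For every $0<|\lambda|<\lambda_0$ and all intervals $\Omega\subset\mathbb Z$ and $I\subset[-2+\delta,2-\delta]$,
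\be\label{1.5}
\P[H_\Omega\text{ has at least two eigenvalues in }I]\le C|\Omega|^2|I|^2+C_\lambda|I|^{2-\ve}.
\ee
\end{proposition}

Thus \eqref{1.2} holds in the bulk for the A-B model, with any given $\beta<1$, at all small couplings.

Theorem 1.1(2) of \cite{Ha} says that, for a bounded nonconstant IID potential, the linearly rescaled eigenvalues have a Poisson limit at any interior point of the spectrum where $\mathcal N$ has a finite positive derivative. With Proposition \ref{P2} this gives the Bernoulli counterpart of \cite[Proposition 5]{B4}.

\begin{corollary}\label{C4}
For every $0<|\lambda|<\lambda_0$ and every $|E_0|\le2-\delta$, the point process $\{n(E-E_0)\}_{E\in\operatorname{Spec}H_{[1,n]}}$ converges in distribution to a Poisson process of intensity $k(E_0)$.
\end{corollary}

For an arbitrary $\lambda$, distinct words in the transfer matrices may be extremely close, and the spectral gap used in \cite{B2} is not available. We use a much weaker fact that holds for all $\lambda$: products of $n$ matrices do not concentrate at scale $e^{-Cn^2}$. As their norms are only $e^{O(\lambda n)}$, there is some scale at which many of them are close together and yet distinct. Seen through the subsequent factors, these products act as a random translation multiplied by a random dilation. Averaging over the dilation shows that they smooth $\nu_E$ in $L^1$, provided $\nu_E$ is already known to be in $L^2$ at coarser scales. A submultiplicative inequality turns this into an $L^p$ estimate and closes an induction on scales.

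Several ideas are borrowed. The use of two parabolic elements and of Galois conjugation comes from \cite{B2}, and that of a free subgroup for non-concentration from \cite{B-G}. Lemma \ref{L7} is an elementary relative of Breuillard's uniform Tits alternative \cite{Br}. That full dimension together with Fourier decay gives absolute continuity is Shmerkin's observation \cite{Sh}, and that nonlinearity produces Fourier decay is the theme of \cite{Ka,B-D,Li}. The overlap count in Lemma \ref{L10} is C\'ordoba's \cite{Co}, and Lemma \ref{L11} adapts \cite{P-S}. The arc-mass identity in \S4 is taken from \cite{Ha}.

\section{\bf Preliminary estimates}

After rescaling $v$ and shifting the energy by $O(\lambda)$, we may assume $\E v=0$, $|v|\le1$ and $\lambda>0$. Throughout, $\lambda$ is small. Let $U_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and let $\tilde U_t$ be its transpose. Then
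\be\label{2.1}
A(v)A(v')^{-1}=U_{-t},\qquad A(v')^{-1}A(v)=\tilde U_t,\qquad t=\lambda(v-v').
\ee
Fix $E=2\cos\kappa$. We conjugate all these matrices by one matrix of norm $O(1)$, chosen so that $A(0)$ becomes the rotation by $\kappa$. Let $g_1,g_2,\dots$ be the resulting IID transfer matrices. Put $\Gamma_n=g_1\cdots g_n$ and let $\mu_n$ be its law. Thus $\|\Gamma_n^{\pm1}\|\le e^{C\lambda n}$.

Swapping the two coordinates conjugates $A(v)$ to $A(v)^{-1}$, and in the new basis this swap is a reflection. So every estimate for the matrices $g_j$ and their stationary measure $\nu$ holds as well for the inverse matrices and their stationary measure $\check\nu$, which is a mirror image of $\nu$.

Points of $\T$ are represented by unit vectors, and $d(x,y)=|x\wedge y|$. Norms on $\T$ refer to normalized Lebesgue measure. For $g\in SL_2(\R)$ we call $\lev g=2\log\|g\|$ the level of $g$. The singular value decomposition provides unit vectors $g^\pm$ with
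\be\label{2.2}
g\xi=\|g\|(g^-\wedge\xi)\,g^++O(|\xi|/\|g\|)\qquad(\xi\in\R^2).
\ee
The action of $g$ on $\T$ has derivative $|gx|^{-2}$ at $x$, and
\be\label{2.3}
\|g\|\,d(x,g^-)\le|gx|\le\|g\|\,d(x,g^-)+\|g\|^{-1},\qquad d(gx,g^+)\le\frac1{\|g\|\,|gx|}.
\ee

Let $\pi$ be any unitary representation of $SL_2(\R)$ and $\Pi=\E\pi(g_1)$. With $t$ as in \eqref{2.1} for independent $v,v'$,
\be\label{2.4}
\|f\|^2-\|\Pi^2f\|^2\ge\tfrac12\E\big[\|\pi(U_t)\Pi f-\Pi f\|^2+\|\pi(\tilde U_t)\Pi f-\Pi f\|^2\big].
\ee
Indeed, put $f'=\Pi f$. The $\tilde U_t$ term equals $\|f'\|^2-\|\Pi f'\|^2$. For the $U_t$ term, use
\[
\|f\|^2-\|f'\|^2=\E\|\pi(g_1)^{-1}f'-f\|^2\ge\tfrac12\E\|\pi(g_1)^{-1}f'-\pi(g_2)^{-1}f'\|^2.
\]
Note that $|t|\ge c\lambda$ with probability at least $c$.

The next lemma is of a known type (compare \cite{S-V-W} and \cite{H-V}). We include a proof that covers the band center.

\begin{lemma}\label{L5}
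{\rm(i)} $\E\|\Gamma_n\|^{-1}\le Ce^{-c\lambda^2n}$.

{\rm(ii)} If $x$ is uniform on $\T$, the density of $\Gamma_nx$ lies between $ce^{-C\lambda^{5/2}n}$ and $Ce^{C\lambda^{5/2}n}$.
\end{lemma}

\begin{proof}
(i) Take $\pi(g)f(x)=|g^{-1}x|^{-1}f(g^{-1}x)$ on $L^2(\T)$. Let $t\ne0$ and $j=\lceil3/|t|\rceil$, and let $X=\{|x_1|\le|x_2|\}$ in the original coordinates. The sets $U_{-jt}X$, $X$, $U_{jt}X$ are disjoint, so for a unit vector $f$
\[
\|f1_X\|\le3^{-1/2}+j\|\pi(U_t)f-f\|.
\]
The same holds for the complement of $X$ with $\tilde U_t$. One of the two left sides is at least $2^{-1/2}$. Hence \eqref{2.4} gives $\|\Pi^2\|\le1-c\lambda^2$, and $\E\|\Gamma_n\|^{-1}\le\langle\Pi^n1,1\rangle$.

(ii) Let $Pf=\E(g_1)_*f$ act on densities. As $P$ preserves positivity, it suffices to find $f$ with $c\le f\le C$ and $P^2f=f+O(\lambda^{5/2})$. The flow $\tilde U_t$ is generated by a vector field $X(\theta)=c'\sin^2(\theta-\theta_0)$ with $|c'|\sim1$. Since $\E v=0$,
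\[
Pf=(f+\lambda^2\mathcal Df)(\cdot-\kappa)+O(\lambda^3\|f\|_{C^3}),\qquad\mathcal Df=\tfrac12\E[v^2]\,(X(Xf)')'.
\]
Put $\epsilon=2\kappa-\pi$. The function $\mathcal D1$ contains only the modes $e^{\pm2i\theta}$ and $e^{\pm4i\theta}$. So if $|\epsilon|\ge\lambda^{1/2}$, we can solve $f_1=(f_1+\mathcal D1)(\cdot-\kappa)$ with a trigonometric polynomial $f_1=O(\lambda^{-1/2})$, and take $f=1+\lambda^2f_1$.

Let $|\epsilon|<\lambda^{1/2}$, and put $a=\frac12\E[v^2]\big(X^2+X(\cdot+\frac\pi2)^2\big)\ge c$. For $f$ bounded in $C^5$,
\[
P^2f-f=-\epsilon f'+\lambda^2\big(\sqrt a\,(\sqrt af)'\big)'+O(\epsilon^2\|f''\|_\infty+\lambda^{5/2}).
\]
Put $s=\epsilon/\lambda^2$ and use the variable $y=\int d\theta/a$. The first two terms cancel if $\phi=\sqrt af$ solves $\partial_y\phi=s(\phi-\sqrt a)$. Take
\[
\phi(y)=\int_0^\infty\sqrt{a(y+r/s)}\,e^{-r}dr,
\]
or $\phi=1$ if $s=0$. Then $c\le f\le C$ and $\|f\|_{C^5}\le C$ uniformly in $s$, and $\|f-1\|_{C^2}\le C/|s|$. Hence $\epsilon^2\|f''\|_\infty\le C\lambda^2|\epsilon|$.
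\end{proof}

\begin{lemma}\label{L6}
For $N\ge1$, $n\ge C_1N/\lambda^2$ and all $x,x'\in\T$,
\be\label{2.5}
\P[d(\Gamma_nx,\Gamma_nx')>e^{-N}]\le Ce^{-3N}.
\ee
In particular $\nu$ is unique. Every arc $I$ satisfies
\be\label{2.6}
c|I|^{1+C\sqrt\lambda}\le\nu(I)\le C|I|^{1-C\sqrt\lambda}.
\ee
\end{lemma}

\begin{proof}
By conditioning on the last factors, we may take $n=\lceil C_1N/\lambda^2\rceil$. For $C_1$ large, Lemma \ref{L5}(i) gives $\P[\|\Gamma_n\|<e^{3N}]\le Ce^{-3N}$. Lemma \ref{L5}(ii) for the inverse matrices gives $\E|\Gamma_nx|^{-2}\le Ce^{C\sqrt\lambda N}$, so $\P[|\Gamma_nx|<2e^{-2N}]\le Ce^{-3N}$. Off these two events, $d(\Gamma_nx,\Gamma_n^+)\le\frac12e^{-N}$ by \eqref{2.3}. This proves \eqref{2.5}. Now take $x$ with law $\nu$, $x'$ uniform and $e^{-N}\sim|I|$, and apply Lemma \ref{L5}(ii) to get \eqref{2.6}.
\end{proof}

By a \emph{word of level} $\ell\ge1$ we mean a random matrix $h=\Gamma_\tau$, where $\tau$ is the first time that $\lev\Gamma_\tau\ge\ell$. Then $\ell\le\lev h\le\ell+1$. Since $(\Gamma_n)_*\nu$ is a bounded martingale, $\nu=\E h_*\nu$. For an arc $I$ with $|I|\ge e^{-\ell}$, and with $CI$ denoting its concentric dilate,
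\be\label{2.7}
\P[h^+\in I]\le2\nu(CI),\qquad\P[h^-\in I]\le C\ell\lambda^{-2}\check\nu(CI)+Ce^{-2\ell}.
\ee
Indeed, by \eqref{2.6} and \eqref{2.3}, $h$ maps half the mass of $\nu$ to within $Ce^{-\ell}$ of $h^+$. This gives the first bound. The same argument for $\Gamma_n^{-1}$ gives $\P[\tau=n,\ h^-\in I]\le2\check\nu(CI)$ for each $n$, and $\P[\tau>C\ell/\lambda^2]\le Ce^{-2\ell}$ by Lemma \ref{L5}(i). In particular, for any $y\in\T$,
\be\label{2.8}
\P[d(h^+,y)\le r]\le Cr^{1/2}\quad\text{if }r\ge e^{-\ell}.
\ee

Fix a smooth even bump $\varphi\ge0$ supported in $[-1,1]$, with $\varphi(0)>0$ and total mass one. For a measure $m$ on $\T$ and $N\ge0$, let $m_N$ be the convolution of $m$ with $\varphi_N=e^N\varphi(e^N\cdot)$. If $m\ge0$, then
\[
\|m_N\|_q^q\sim e^{N(q-1)}\sum_Im(I)^q,
\]
where $I$ runs over a partition into arcs of length $\sim e^{-N}$. Also $\|m_M\|_q\le C\|m_N\|_q$ for $M\le N$. By \eqref{2.6},
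\be\label{2.9}
c\le\nu_N\le C\quad\text{for }N\le N_0:=\lfloor\lambda^{-1/2}\rfloor.
\ee

\section{\bf Proof of Proposition \ref{P1}}

We must control $\nu_N$ for $N>N_0$. Such an $N$ is large, and $\lambda^{-1}\le N^2$. The induction rests on three ingredients.

\medskip\noindent
{\bf 1. Non-concentration at an arbitrary coupling}

Consider the two pairs of matrices
\be\label{3.1}
(U_t^6,\ \tilde U_t^6)\qquad\text{and}\qquad(U_t\tilde U_t,\ \tilde U_tU_t).
\ee

\begin{lemma}\label{L7}
Let $0<|t|\le1$ and $m\ge1$. For at least one of the pairs \eqref{3.1}, every nontrivial reduced word $W$ of length at most $m$ in that pair satisfies $\|W-1\|\ge|t|^{2m}e^{-Cm^2}$.
\end{lemma}

\begin{proof}
We work in the original basis. Take a nontrivial reduced word of length at most $m$ in each pair, and replace $t$ by a variable $s$. Let $P_1,\dots,P_8\in\mathbb Z[s]$ be the entries of the two matrices $W-1$. They have degree at most $2m$ and coefficients at most $e^{Cm}$. We must bound $\max_i|P_i(t)|$ from below.

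We claim that the $P_i$ have no common complex root $s\neq0$. Suppose that $|a|\ge3$ for the complex absolute value, or that $|a|>1$ for a non-archimedean one. Then $U_a$ maps nonzero vectors with $|x_1|\le|x_2|$ to vectors with $|x_1|>|x_2|$, and $\tilde U_a$ does the reverse. So a nonempty alternating product of such matrices moves the vector $(1,1)$.

Applied to the first word, this excludes all roots with $|s|\ge\frac12$. In particular some $P_i$, say $P_1$, is nonzero, and a common root $s\neq0$ is algebraic. If $2s$ is an algebraic integer, then $s$ has a Galois conjugate of modulus at least $\frac12$, which is again a common root. This is impossible. Otherwise $|s|\ge|2s|>1$ for some non-archimedean absolute value on $\mathbb Q(s)$. No cancellation occurs when the second word is written out, so it is an alternating product of matrices $U_a,\tilde U_a$ with $a\in\{\pm s,\pm2s\}$. It is therefore not the identity, and the claim follows.

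Write $P_1=s^rP$ with $P(0)\ne0$. By the claim, there is an integer $0\le j\le14m$ for which $Q=\sum_ij^{i-1}P_i$ vanishes at no root of $P$. If $P$ or $Q$ is a nonzero constant we are done. Otherwise their resultant is a nonzero integer. It equals $A_1P+A_2Q$, where $A_1,A_2$ are polynomials of degree less than $2m$ with coefficients at most $e^{Cm^2}$. Hence $1\le e^{Cm^2}(|t|^{-2m}|P_1(t)|+|Q(t)|)$.
\end{proof}

\begin{lemma}\label{L8}
There are constants $c_0,C_2$ such that, for $n\ge\log\frac1\lambda$, every set of matrices of diameter at most $e^{-C_2n^2}$ has $\mu_n$-measure at most $e^{-c_0n}$.
\end{lemma}

\begin{proof}
Let $\pi$ be the left regular representation of $SL_2(\R)$. Let $B$ be the ball of radius $r=e^{-C'n^2}$ around the identity, with $C'$ large, and let $|B|$ be its Haar measure. Put $f_j=\Pi^j1_B=\E1_{\Gamma_jB}$. The norms $\|f_j\|$ decrease from $|B|^{1/2}$. We show that
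\be\label{3.2}
\|f_n\|^2\le e^{-cn}|B|.
\ee
We may assume that $\|f_j\|^2\ge e^{-n/10}|B|$ for all $j\le n$.

Fix $t$ with $c\lambda\le|t|\le1$, and let $(a,b)$ be the pair given by Lemma \ref{L7} for $m=4n$. Let $S$ be the average of $\pi(a^{\pm1})$ and $\pi(b^{\pm1})$. Then
\[
\langle S^{2n}f_j,f_j\rangle=\E\,|W\Gamma_jB\cap\Gamma_j'B|,
\]
where $\Gamma_j'$ is an independent copy of $\Gamma_j$ and $W$ is a simple random walk of $2n$ steps on the free group. Given $\Gamma_j$ and $\Gamma_j'$, two words $W_1,W_2$ with a nonempty intersection satisfy $\|W_1^{-1}W_2-1\|\le e^{Cn}r$. By Lemma \ref{L7} they are the same element of the free group. By Kesten's theorem \cite{Ke}, each element has probability at most $(\sqrt3/2)^{2n}$. So $\langle S^{2n}f_j,f_j\rangle\le(\sqrt3/2)^{2n}|B|$, and Jensen's inequality gives
\[
\langle Sf_j,f_j\rangle\le\frac{\sqrt3}2e^{1/20}\|f_j\|^2\le0.92\,\|f_j\|^2.
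\]
Hence $a$ or $b$, and therefore $U_t$ or $\tilde U_t$, moves $f_j$ by at least $c\|f_j\|$. Now \eqref{2.4} gives $\|f_{j-1}\|^2\ge(1+c)\|f_{j+1}\|^2$, which proves \eqref{3.2}.

Let $B'$ be the ball of radius $r/4$. On $\gamma B'$ we have $f_n\ge\mu_n(\gamma B')$, so $\mu_n(\gamma B')^2\le Ce^{-cn}$ for every $\gamma$. For $C_2$ large, a subset of $\operatorname{supp}\mu_n$ of diameter $e^{-C_2n^2}$ lies in one such set $\gamma B'$.
\end{proof}

What matters is that $c_0$ does not depend on $\lambda$. Call a measure $\zeta\ge0$ on $SL_2(\R)$ an \emph{$(L,N)$-noise} if it has mass at most $1$, is supported in $\{\|Y-1\|\le e^{-L}\}$, and gives every ball of radius $e^{-1.05L}$ mass at most $\exp(-N^{1/5})$.

\begin{lemma}\label{L9}
Let $N>N_0$ and $N^{1/4}\le n\le N^{1/3}$. There are $L\in[cn,Cn^2]$ and a set $\mathcal C$ with $\mu_n(\mathcal C)\ge c(n/L)^{1/2}$ such that
\be\label{3.3}
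\mu_n|_{\mathcal C}=\sum_Qp_Q\,\gamma_Q\zeta_Q .
\ee
Here $p_Q\ge0$, $\sum p_Q\le1$, $\gamma_Q\in\operatorname{supp}\mu_n$, and $\gamma_Q\zeta_Q$ is the left translate of an $(L,N)$-noise $\zeta_Q$.
\end{lemma}

\begin{proof}
Put $l_j=\frac{c_0}{20}n\,(1.01)^j$, and let $J\le C\log n$ be the first index with $l_J\ge2C_2n^2$. Let $Q_j(g)$ be the cube of the grid $e^{-l_j}\mathbb Z^4$ that contains the matrix $g$. Since $\|\Gamma_n\|\le e^{C\lambda n}$, at most $e^{c_0n/4}$ cubes of the coarsest grid have positive measure. So $\mu_n(Q_0(\Gamma_n))\ge e^{-c_0n/2}$ with probability at least $\frac12$. On the other hand, $\mu_n(Q_J(\Gamma_n))\le e^{-c_0n}$ by Lemma \ref{L8}. Hence the sets
\[
\mathcal C_j=\{g:\ \mu_n(Q_{j+1}(g))\le e^{-c_0n/2J}\mu_n(Q_j(g))\},\qquad 0\le j<J,
\]
have total measure at least $\frac12$. One of them has $\mu_n(\mathcal C_j)\ge c(1.01)^{-j/2}$. Take $\mathcal C=\mathcal C_j$ and $L=0.99\,l_j$.

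For each cube $Q$ of the $j$-th grid with $p_Q=\mu_n(Q)>0$, choose $\gamma_Q\in Q\cap\operatorname{supp}\mu_n$ and put $\zeta_Q=p_Q^{-1}\gamma_Q^{-1}(\mu_n|_{\mathcal C\cap Q})$. Multiplication by $\gamma_Q^{\pm1}$ distorts distances by at most $e^{C\lambda n}\le e^{l_j/200}$. So $\zeta_Q$ has the required support, and a ball of radius $e^{-1.05L}$ is carried by $\gamma_Q$ into at most $16$ cubes of the next grid. Its $\zeta_Q$-measure is thus at most $16e^{-c_0n/2J}\le\exp(-N^{1/5})$.
\end{proof}

\medskip\noindent
{\bf 2. Smoothing by a noise}

Let $\mathcal T_N$ be the class of functions $\psi=\Psi'$ on $\T$ with $|\Psi|\le e^{-N}$, $|\psi|\le1$ and $|\psi'|\le e^N$. The convolution of $\varphi_N-\varphi_{N-1}$ with a function bounded by $1$ lies in $C\mathcal T_N$. Hence for any measure $m$
\be\label{3.4}
\|m_N-m_{N-1}\|_1\le C\sup_{\psi\in\mathcal T_N}\Big|\int\psi\,dm\Big|.
\ee
From now on, $w=N^{1/6}$.

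\begin{lemma}\label{L10}
Let $N>N_0$ and $cN^{1/4}\le L\le N$, and assume $\|\nu_L\|_2\le C$. Let $\zeta$ be an $(L,N)$-noise, and let $g\in SL_2(\R)$ satisfy $1.1L\le N-\lev g\le1.2L$. Then
\be\label{3.5}
\Big|\iint\psi(gY\xi)\,d\zeta(Y)\,d\nu(\xi)\Big|\le e^{-w/3}\qquad(\psi\in\mathcal T_N).
\ee
\end{lemma}

\begin{proof}
We will use the standard bound, valid for measures $m\ge0$ on $\R$,
\be\label{3.6}
\int_{|\omega|\le Z}|\hat m(\omega)|^2d\omega\le CZ\,(m\times m)\{|s-s'|\le1/Z\}.
\ee
Write $\nu=\E h_*\nu$ with $h=h_1h_2$, where $h_1,h_2$ are independent words of level $L/2$. Put
\[
\sigma_i=\|h_i\|,\qquad u=h_1^+,\quad y=h_1^-,\quad x=h_2^+,\quad z=h_2^-,\qquad\sigma=\sigma_1\sigma_2\,(y\wedge x).
\]
By \eqref{2.2}, and because $h^{-1}$ is the adjugate of $h$,
\be\label{3.7}
h\xi=\sigma(z\wedge\xi)u+O(|\xi|),\qquad h^{-1}\xi=-\sigma(u\wedge\xi)z+O(|\xi|).
\ee

\smallskip\noindent
{\it Step 1. Removing exceptional words.}
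Let $r=e^{-0.23L}$. Call $x$ \emph{light} if its own law gives the $r$-neighborhood of $x$ mass at most $e^wr$, and likewise for $y$. For any arc $I$ with $|I|\ge r$,
\be\label{3.8}
\P[x\in I,\ x\text{ light}]+\P[y\in I,\ y\text{ light}]\le Ce^w|I|.
\ee
By \eqref{2.7}, the laws of $x$ and $y$, smoothed at scale $r$, have $L^2$ norm at most $CL\lambda^{-2}\le CN^5$. By Markov's inequality, both points are light except with probability $CN^{10}e^{-w}$. Let $\mathcal G$ be the event that both are light and that $d(x,y)\ge e^{-w}$ and $d(u,g^-)\ge e^{-w}$. With \eqref{2.8} we get $\P[\mathcal G^c]\le Ce^{-w/2}$.

\smallskip\noindent
{\it Step 2. The noise becomes a translation.}
Fix $h_1,h_2$ in $\mathcal G$. Parametrize $\T\setminus\{z\}$ by the vectors $\xi_s=z^\perp+sz$, $s\in\R$, where $z\wedge z^\perp=1$. Let $\nu^z$ be $\nu$ in this coordinate, restricted to $|s|\le e^w$. By \eqref{2.6} this discards mass $O(e^{-w/2})$. The coordinate $s$ expands distances, so \eqref{3.6} gives
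\be\label{3.9}
\int_{|\omega|\le e^{0.21L}}|\widehat{\nu^z}(\omega)|^2d\omega\le C\|\nu_L\|_2^2\le C.
\ee
Since $|\sigma|\le Ce^{L/2}$ and $\|Y-1\|\le e^{-L}$, it follows from \eqref{3.7} that
\[
h^{-1}Yh\,\xi=\xi+t(Y)(z\wedge\xi)z+O(e^{-L/2}|\xi|),\qquad t(Y)=-\sigma^2(u\wedge Yu)=O(1).
\]
Thus $h^{-1}Yh$ sends $s$ to $s+t(Y)+O(e^{2w-L/2})$ when $|s|\le e^w$.

For $|s|\le3e^w$ we have $gh\xi_s=\sigma gu+O(e^w\|g\|)$ and $|ghz|\le C\|g\|$, while $|\sigma gu|\ge e^{L/2-2w}\|g\|$. So the direction $\gamma(s)\in\T$ of $gh\xi_s$ satisfies $|\gamma'|\sim|\sigma gu|^{-2}$ and $|\gamma''|\le|\gamma'|$. Put $R=e^N|\sigma gu|^{-2}$. The hypothesis on $\lev g$ gives
\[
ce^{0.1L}\le R\le e^{0.2L+4w}.
\]
Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Put $f(s)=\chi(e^{-w}s)\psi(\gamma(s))$. Then
\[
\|f\|_2\le Ce^{w/2},\qquad|f'|\le CR,\qquad f=\Phi'+O(1/R),
\]
where $\Phi=\chi(e^{-w}\cdot)\,\Psi(\gamma)/\gamma'=O(1/R)$. By the bound on $f'$,
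\[
\iint\psi(gYh\xi)\,d\zeta\,d\nu=\iint f(s+t(Y))\,d\zeta(Y)\,d\nu^z(s)+O(e^{-w/2}).
\]
The last two properties of $f$ show that a smooth Fourier cutoff to $|\omega|\in\mathcal B=[e^{0.09L},e^{0.21L}]$ changes $f$ by $O(e^{-L/200})$ in sup norm. By Plancherel and Cauchy--Schwarz, the left side of \eqref{3.5} is therefore at most
\be\label{3.10}
Ce^{-w/2}+Ce^{w/2}\big(\E[1_{\mathcal G}\,\mathcal I]\big)^{1/2},\qquad
\mathcal I=\int_{\mathcal B}\Big|\int e^{i\omega t(Y)}d\zeta\Big|^2|\widehat{\nu^z}(\omega)|^2d\omega.
\ee

\smallskip\noindent
{\it Step 3. Most frequencies are damped.}
Put $b=\sigma_2^2e^{-L/2}\in[1,e]$ and $T(Y)=\sigma_1^2e^{L/2}(u\wedge Yu)=O(1)$. Define
\[
\Theta(a)=\Big|\int\exp\big(ie^aT(Y)\big)\,d\zeta(Y)\Big|^2\le1.
\]
This function depends on $h_1$ only, and
\be\label{3.11}
\Big|\int e^{i\omega t(Y)}d\zeta\Big|^2=\Theta\big(\log(b\omega)+2\log d(x,y)\big).
\ee
On $\mathcal G$ and for $\omega\in\mathcal B$, the argument of $\Theta$ lies well inside $\mathcal J=[0.08L,0.22L]$. By \eqref{3.6}, applied on each unit interval in $\mathcal J$,
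\[
\int_{\mathcal J}\Theta\le CL\,(\zeta\times\zeta)\{|u\wedge(Y-Y')u|\le e^{-1.08L}\}.
\]
The pairs with $\|Y-Y'\|\le e^{-1.05L}$ have mass at most $\exp(-N^{1/5})$. Consider any other pair. Since both determinants equal $1$, we have $|\operatorname{tr}(Y-Y')|\le Ce^{-L}\|Y-Y'\|$. So the quadratic form $u\wedge(Y-Y')u$ has norm at least $ce^{-1.05L}$. The displayed condition then confines $u$ to two arcs of length $Ce^{-0.015L}$, which by \eqref{2.8} has probability $O(e^{-L/200})$. Hence
\be\label{3.12}
\E\int_{\mathcal J}\Theta\le CL\exp(-N^{1/5}).
\ee

\smallskip\noindent
{\it Step 4. The dilation avoids the other frequencies.}
Define a measure $m$ on $\T\times\R$ by
\[
\int F\,dm=\E\Big[1_{\{x\text{ light}\}}\int_{\mathcal B}F(x,\log(b\omega))\,|\widehat{\nu^z}(\omega)|^2d\omega\Big].
\]
It involves $h_2$ only. By \eqref{3.9} and \eqref{3.8}, its mass is $O(1)$, and $m(I\times\R)\le Ce^w|I|$ for arcs with $|I|\ge r$. Put
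\[
\Lambda_y(a)=\frac1{2r}\,m\{(x',a'):\ |a'+2\log d(x',y)-a|\le r\}.
\]
On $\mathcal J$ we have $|\Theta'|\le Ce^{0.22L}$, so $\Theta$ differs from its average at scale $r$ by $O(e^{-L/100})$. Therefore, by \eqref{3.11} and Cauchy--Schwarz,
\begin{align}
\E[1_{\mathcal G}\,\mathcal I]&\le\E\Big[1_{\{y\text{ light}\}}\int_{\mathcal J}\Theta\Lambda_y\Big]+Ce^{-L/100}\notag\\
&\le\Big(\E\int_{\mathcal J}\Theta\Big)^{1/2}\Big(\E\big[1_{\{y\text{ light}\}}\|\Lambda_y\|_2^2\big]\Big)^{1/2}+Ce^{-L/100}.\label{3.13}
\end{align}
Next,
\[
\|\Lambda_y\|_2^2\le\frac1{2r}(m\times m)\Big\{\Big|a'-a''+2\log\frac{d(x',y)}{d(x'',y)}\Big|\le2r\Big\}.
\]
As a function of $y$, the logarithm is monotone on each of the two arcs between $x'$ and $x''$. Its derivative has modulus
\[
\frac{d(x',x'')}{d(x',y)\,d(x'',y)}\ge d(x',x'').
\]
So for fixed $(x',a')$ and $(x'',a'')$, the condition confines $y$ to two arcs of length $2r/d(x',x'')$. By \eqref{3.8} and a dyadic decomposition of $d(x',x'')$,
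\[
\E\big[1_{\{y\text{ light}\}}\|\Lambda_y\|_2^2\big]\le Ce^w\iint\frac{dm\,dm}{\max(d(x',x''),r)}\le CLe^{2w}.
\]
Together with \eqref{3.12} and \eqref{3.13}, this gives $\E[1_{\mathcal G}\,\mathcal I]\le\exp(-N^{1/5}/3)$. Substituting in \eqref{3.10} proves \eqref{3.5}.
\end{proof}

\medskip\noindent
{\bf 3. Submultiplicativity}

For $m\ge0$ and $2\le q\le p+1$, put
\[
|m|_{q,N}=\sup_{i\ge0}e^{-i/5}\|m_{N+i}\|_q.
\]
By \eqref{2.6}, $|\nu|_{q,0}\le C$.

\begin{lemma}\label{L11}
Let $h$ be a word of level $\ell\le N$, let $F$ be an event, and let $\alpha(I)=\P[F,\ h^+\in I]$. Then for every deterministic measure $m\ge0$,
\be\label{3.14}
\big|\E[1_F\,h_*m]\big|_{q,N}\le C\|\alpha_\ell\|_q\,|m|_{q,N-\ell}.
\ee
\end{lemma}

\begin{proof}
Split $\T$ into the sets $S_j=\{e^{-j-1}<d(\cdot,h^-)\le e^{-j}\}$ for $0\le j<\lfloor\ell\rfloor$, and one remaining arc $S_{\lfloor\ell\rfloor}$ around $h^-$. By \eqref{2.3}, $h$ has derivative $\sim e^{2j-\ell}$ on $S_j$, and it maps $S_j$ to within $Ce^{j-\ell}$ of $h^+$. Hence $f_{h,j}=(h_*(m|_{S_j}))_N$ is supported within $Ce^{j-\ell}$ of $h^+$, and
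\[
\|f_{h,j}\|_q^q\le Ce^{(\ell-2j)(q-1)}\|m_{N-\ell+2j}\|_q^q.
\]
Write $B(x,r)$ for the $r$-neighborhood of $x$. By H\"older's inequality,
\[
\big(\E[1_Ff_{h,j}(x)]\big)^q\le\alpha\big(B(x,Ce^{j-\ell})\big)^{q-1}\,\E[1_Ff_{h,j}(x)^q].
\]
Integrate in $x$, and use
\[
\int\alpha\big(B(u,Ce^{j-\ell})\big)^{q-1}d\alpha(u)\le Ce^{(j-\ell)(q-1)}\|\alpha_\ell\|_q^q.
\]
Since $1-1/q\ge\frac12$, this gives
\[
\|\E[1_Ff_{h,j}]\|_q\le Ce^{-j/2}\|\alpha_\ell\|_q\|m_{N-\ell+2j}\|_q.
\]
Replace $N$ by $N+i$ and sum over $j$. As $\sum_je^{-j/2+2j/5}<\infty$, we obtain \eqref{3.14}.
\end{proof}

\medskip\noindent
{\bf Proof of Proposition \ref{P1}.}

Put $p_N=p+1/\log N$. We prove by induction on the integer $N>N_0$ that
\be\label{3.15}
\|\nu_N-\nu_{N-1}\|_{p_N}\le N^{-K-1}.
\ee
The exponents $p_N$ decrease. So by \eqref{2.9} and the induction hypothesis, for every integer $3\le M<N$,
\be\label{3.16}
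\nu_M=f_1+f_2\quad\text{with}\quad0\le f_1\le C,\quad\|f_2\|_{p_M}\le1/N_0.
\ee

We first draw two consequences. In Lemma \ref{L11}, \eqref{2.7} shows that $\alpha_\ell\le C\nu_M$ pointwise, for an integer $M=\ell-O(1)$ with $M\le\ell$. Also $\|\alpha_\ell\|_1=\P[F]$. Split $\alpha_\ell$ into the part below a large constant and the rest. For large $\ell<N$ and $2\le q\le p_\ell$, \eqref{3.16} then gives
\be\label{3.17}
\|\alpha_\ell\|_q\le C\big(\P[F]^{1/(p+1)}+1/N_0\big).
\ee
Take $\ell=M_*:=\lceil N^{9/10}\rceil$, let $F$ be the sure event, and apply \eqref{3.14} $\lceil N/M_*\rceil$ times. This gives the rough bound
\be\label{3.18}
\|\nu_N\|_{p_{M_*}}\le\exp(CN^{1/10}).
\ee

\smallskip\noindent
{\it Placing the noise.}
Let $n_1,\dots,n_s$ be the powers of $2$ in $[N^{1/4},N^{1/3}]$, so $s\sim\log N$. Let $L_i$ and $\mathcal C_i$ be given by Lemma \ref{L9} for $n_i$. Number them so that $L_1\le\dots\le L_s$. Since the $n_j$ are distinct powers of $2$ and $n_j\le CL_j$, we have $\sum_{j\le i}(n_jL_j)^{1/2}\le CL_i$. So for a small constant $c_1$ the numbers
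\[
M_i=1.14L_i+c_1\sum_{j\le i}(n_jL_j)^{1/2}\qquad(1\le i\le s)
\]
satisfy $M_i\le1.15L_i\le CN^{2/3}$. Put $M_0=0$ and $M_{s+1}=N$. Read off from $g_1,g_2,\dots$ successive independent words $h_{s+1},h_s,\dots,h_1$, where $h_i$ has level $M_i-M_{i-1}$. Then
\[
\nu=\E\,(h_{s+1}h_s\cdots h_1)_*\nu.
\]

Let $\delta_0$ be a small constant, chosen below independently of $\lambda$. For $i\le s$ put $T_i=\lceil\mu_{n_i}(\mathcal C_i)^{-1}\log(1/\delta_0)\rceil$. Cut the first $T_in_i$ factors of $h_i$ into $T_i$ consecutive products of length $n_i$, which we call \emph{trials}. Any product of at most $T_in_i$ factors has level at most
\be\label{3.19}
C\lambda n_iT_i\le C(\delta_0)\,\lambda\,(n_iL_i)^{1/2}<c_1(n_iL_i)^{1/2}\le\min(M_i-M_{i-1},\ 0.01L_i),
\ee
provided $\lambda$ is small in terms of $\delta_0$. So the trials are completed before $h_i$ is.

A trial in $h_i$ \emph{succeeds} if it lies in $\mathcal C_i$. Let $F_i$ be the event that no trial in $h_i$ succeeds. These events are independent, and $\P[F_i]\le\delta_0$. Decompose $\nu=\nu'+\nu''$, where
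\[
\nu''=\E\big[1_{F_1\cap\dots\cap F_s}\,(h_{s+1}\cdots h_1)_*\nu\big].
\]

\smallskip\noindent
{\it The measure $\nu''$.}
Apply \eqref{3.14} and \eqref{3.17} to each of $h_{s+1},\dots,h_1$, with $q=p_N$. We obtain
\be\label{3.20}
\|\nu''_N-\nu''_{N-1}\|_{p_N}\le C|\nu''|_{p_N,N}\le C\big[C(\delta_0^{1/(p+1)}+1/N_0)\big]^s\le\tfrac12N^{-K-1}.
\ee
The last inequality holds because $s\ge c\log N$, once $\delta_0$ and then $\lambda$ are small enough.

\smallskip\noindent
{\it The measure $\nu'$.}
We split $\nu'$ according to the first successful trial. There are at most $N$ trials. Fix one of them, say in $h_i$. Let $G$ be the product of all the factors preceding it, and let $F$ be the event that no earlier trial succeeded. By optional stopping and \eqref{3.3}, its contribution to $\int\psi\,d\nu'$ is
\be\label{3.21}
\E\Big[1_F\sum_Qp_Q\iint\psi(G\gamma_QY\xi)\,d\zeta_Q(Y)\,d\nu(\xi)\Big].
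\ee
For any matrices $g,h$ we have $\|g\|\|h\|\,d(h^+,g^-)\le\|gh\|\le\|g\|\|h\|$. All our words have level at least $w$. So by \eqref{2.8}, except with probability $Cse^{-w/2}$,
\[
\lev(h_{s+1}\cdots h_{i+1})=N-M_i+O(sw).
\]
By \eqref{3.19}, the earlier trials in $h_i$ and the factor $\gamma_Q$ change this level by at most $0.01L_i$. As $sw=o(L_i)$, we then have $1.1L_i\le N-\lev(G\gamma_Q)\le1.2L_i$. Moreover $\|\nu_{L_i}\|_2\le C$ by \eqref{3.16}. Lemma \ref{L10} therefore bounds \eqref{3.21} by $e^{-w/3}+Cse^{-w/2}$ for $\psi\in\mathcal T_N$. Summing over the trials and using \eqref{3.4},
\be\label{3.22}
\|\nu'_N-\nu'_{N-1}\|_1\le e^{-w/4}.
\ee

Since $0\le\nu'\le\nu$, the $L^{p_{M_*}}$ norm of the same function is at most $\exp(CN^{1/10})$ by \eqref{3.18}. Also $p_{M_*}-p_N\ge c/\log N$. Interpolating with \eqref{3.22},
\[
\|\nu'_N-\nu'_{N-1}\|_{p_N}\le\exp\Big(-\frac{cN^{1/6}}{\log N}+CN^{1/10}\Big)\le\tfrac12N^{-K-1}.
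\]
With \eqref{3.20}, this proves \eqref{3.15}.

Summing \eqref{3.15}, we see that $\nu$ has a density $\rho$, and that for integers $N\ge N_0$
\be\label{3.23}
\rho=\nu_N+b_N,\qquad\|\nu_N\|_{C^1}\le Ce^{2N},\qquad\|b_N\|_p\le N^{-K}.
\ee
Up to constants, \eqref{3.23} and \eqref{2.9} survive when the conjugation of \S2 is undone. Taking $N=N_0$ gives $\|\rho_E\|_p\le C$. Taking $e^{3N}\sim1/r$ gives the modulus of continuity. \qed

\section{\bf Proof of Propositions \ref{P2} and \ref{P3}}

We apply Proposition \ref{P1} with $p=2$. Let $E<E'=E+\eta$, with $\eta$ small. For the solution of $H\psi=E\psi$ with $\psi_0=0$, the slopes $x_n=\psi_{n+1}/\psi_n$ obey
\be\label{4.1}
x_n(E)=E-\lambda v_n-1/x_{n-1}(E),\qquad x_0=\infty.
\ee
This is the projective action of \eqref{1.3}. Lift it, continuously in $E$ and $v_n$, to the line covering $\T$, oriented so that $x$ increases. Call the lifted orbit $\theta_n(E)$. It increases strictly with $E$ for $n\ge1$, and $E\in\operatorname{Spec}H_{[1,n]}$ exactly when $x_n(E)=0$. Thus the number of eigenvalues in $I=(E,E']$ is the number of lifts of $x=0$ in $(\theta_n(E),\theta_n(E')]$.

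As in \cite{Ha}, extend $\check\nu_E$ periodically to the covering line, and put
\[
Z_n=\check\nu_E\big((\theta_n(E),\theta_n(E')]\big).
\]
This differs from the eigenvalue count by at most $1$. By stationarity of $\check\nu_E$, a step at energy $E$ preserves the mass of any arc on average. A step at energy $E'$ is the step at energy $E$ followed by $x\mapsto x+\eta$. Hence $Z_n$ is a nonnegative submartingale, and
\be\label{4.2}
\E Z_n=\sum_{j=1}^n\E\,\check\nu_E\big((x_j(E')-\eta,\ x_j(E')]\big),
\ee
where the interval is read as empty if $x_j(E')=\infty$.

\medskip\noindent
{\bf Proof of Proposition \ref{P2}.}
Divide \eqref{4.2} by $n$ and let $n\to\infty$. By \eqref{2.5}, the law of $x_j(E')$ tends to $\nu_{E'}$. Let $f_E,\check f_E\in L^2(\R)$ be the densities of $\nu_E,\check\nu_E$ in the coordinate $x$. We obtain
\be\label{4.3}
\frac{\mathcal N(E')-\mathcal N(E)}{\eta}=\int_\R f_{E'}(x)\,\frac1\eta\int_{x-\eta}^x\check f_E(x')\,dx'\,dx.
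\ee

Next we compare $\rho_E$ with $\rho_{E'}$ in the original angular coordinate. Take $N=\lfloor c\lambda^2\log(1/\eta)\rfloor$, which exceeds $N_0$ for small $\eta$. Apply $n=\lceil3C_1N/\lambda^2\rceil$ transfer matrices, with the same potential, to samples of $\nu_E$ and $\nu_{E'}$. By \eqref{2.5}, this couples the two measures with mean distance at most $Ce^{-3N}+C^n\eta\le Ce^{-3N}$. Now write $\|\rho_E-\rho_{E'}\|_2^2$ as a scalar product, and decompose one factor by \eqref{3.23}. This gives
\[
\|\rho_E-\rho_{E'}\|_2^2\le Ce^{2N}e^{-3N}+CN^{-K}\|\rho_E-\rho_{E'}\|_2.
\]
Hence $\|\rho_E-\rho_{E'}\|_2\le C_\lambda(\log\frac1\eta)^{-K}$. The same bound follows for $f_E$ and $\check f_E$ in $L^2(\R)$. So we may pass to the limit in \eqref{4.3} from either side, and
\be\label{4.4}
k(E)=\int_\R f_E\,\check f_E\,dx.
\ee
The bounds $k\le C$ and \eqref{1.4} follow. By \eqref{2.9} and \eqref{3.23} with $N=N_0$, each of the two angular densities is within $C/N_0$ in $L^2$ of a function lying between $c$ and $C$. Therefore $k\ge c-C/N_0\ge c/2$. \qed

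\medskip\noindent
{\bf Proof of Proposition \ref{P3}.}
We may assume $\Omega=[1,n]$ and $I=(E,E']$ with $\eta$ small. The arcs in \eqref{4.2} have angular length $O(\eta)$. By \eqref{2.6}, each term is at most $C\eta^{1-C\sqrt\lambda}$. For $j\ge C\lambda^{-2}\log(1/\eta)$ we can do better. By \eqref{2.5}, $x_j(E')$ can be coupled to within $O(\eta)$ of a sample of $\nu_{E'}$, except with probability $O(\eta^3)$. The term is then at most $C\eta\|\rho_E\|_2\|\rho_{E'}\|_2+C\eta^3\le C\eta$. Hence
\be\label{4.5}
\E Z_n\le Cn\eta+C_\lambda\eta^{1-\ve/2}.
\ee

Measure angles in the basis of \S2 for the energy $E$, and put $D_j=\theta_j(E')-\theta_j(E)$. Then $D_j\le(1+C\lambda)D_{j-1}+C\eta$. By \eqref{2.6}, $D_j\ge1$ implies $Z_j\ge c$. Doob's inequality gives
\be\label{4.6}
\P\big[\max_{j\le n}D_j\ge1\big]\le C\,\E Z_n.
\ee

Run the lifted recursion backwards from a fixed lift of $x_n=0$, and call the orbit $\tilde\theta_j(E)$. Put $\tilde D_j=\tilde\theta_j(E)-\tilde\theta_j(E')$. This depends only on $v_{j+1},\dots,v_n$. The reflection $x\mapsto1/x$ turns the backward recursion into \eqref{4.1}, so $\tilde D_j$ has the law of $D_{n-j}$.

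Suppose that $I$ contains two eigenvalues. Then $(\theta_n(E),\theta_n(E')]$ contains two consecutive lifts of $0$. Pull the first back at energy $E$ and the second at energy $E'$. We find that $D_j+\tilde D_j>\pi$ for every $j\le n$. In particular, the first time $\tau$ with $D_\tau\ge1$ satisfies $\tau\le n$. Since $D_\tau\le2$, we have $\tilde D_\tau\ge1$. The events $\{\tau=j\}$ and $\{\tilde D_j\ge1\}$ are independent. So by \eqref{4.6} the probability in \eqref{1.5} is at most
\[
\sum_{j\le n}\P[\tau=j]\,\P[\tilde D_j\ge1]\le C(\E Z_n)^2,
\]
and \eqref{4.5} completes the proof. \qed

\section{\bf Comments}

For $K\ge2$, \eqref{1.4} makes $k$ Dini continuous. By the Thouless formula, the Lyapunov exponent is then also $C^1$ on $(-2+\delta,2-\delta)$ at every small coupling.

Our argument does not give the higher derivatives of $k$ that \cite{B2} provides for its algebraic couplings. The loss comes from the scale $e^{-Cn^2}$ in Lemma \ref{L8} and from the lack of control over $L$ in Lemma \ref{L9}. We gain only a constant factor for each dyadic value of $n$, and hence a power of $N$ in \eqref{3.20}. We also do not prove that $\rho_E$ is bounded, which would allow $\ve=0$ in \eqref{1.5}, and we do not treat the band edges. Some smallness of $\lambda$ is necessary, by \cite{C-K-M,M-M}.

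\end{document}
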